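\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{problem}{Problem}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Om}{\Omega}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}

\title{\sc The limit shape of competitive erosion with three or more colours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Propp's competitive erosion, random walkers of different colours capture each other's territory. We determine the equilibrium territories of $k\geq3$ colours issuing from point sources, in any Lipschitz domain and in any dimension, when each colour moves less than half of the time. As the mesh tends to zero, the territories approach the supports of a segregated state characterized by differential inequalities. This state is unique except in a resonant case, which never occurs for three colours. When it is unique, it is reached in the optimal number of steps, and in equilibrium no foreign site survives inside a territory. In the plane the limit is conformally invariant.
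\end{abstract}

\section{Introduction}

Competitive erosion was introduced by Propp in 2003 as a competitive version of internal diffusion limited aggregation \cite{LBG}. Every site of a finite graph carries a colour, and every colour has a source. A random walk leaves one of the sources, moves until it meets a site of another colour, and converts that site to its own colour. Propp predicted that two colours in a planar domain separate along a deterministic, conformally invariant curve. Ganguly, Levine, Peres and Propp \cite{GLPP} proved separation on the discrete cylinder. Ganguly and Peres \cite{GP} confirmed the prediction in smooth simply connected planar domains, with sources spread over small regions near two boundary points. In both cases the interface is a level line of a single harmonic function.

With three or more colours the volumes of the territories are not conserved, interfaces meet at junctions, and in general no harmonic function has the territories as its nodal domains. Viklund and Witt Nystr\"om \cite{VW} studied a continuum model of several competing planar droplets and described its stationary states by quadratic differentials. They also conjectured a scaling limit for the dynamics of a related lattice model, a question which we do not address. To our knowledge, no limit shape theorem has been proved for competitive erosion with more than two colours. The purpose of this paper is to prove one, in every dimension.

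Let $\Om\subset\R^N$ be a bounded domain, let $z_1,\dots,z_k\in\Om$ be the sources, and let colour $i$ move with probability $a_i<1/2$. Put $m_i=a_i\delta_{z_i}$. The limit shapes turn out to be the partitions $\omega_i=\{u_i>0\}$ given by the class
\[
\cS=\left\{(u_1,\dots,u_k):\ \begin{array}{l}u_i\geq0,\quad u_iu_j=0\ \text{ if }i\neq j\\ -\Delta u_i\leq m_i,\quad -\Delta\wh u_i\geq\wh m_i\end{array}\right\},
\qquad \wh u_i=u_i-\sum_{j\neq i}u_j,
\]
with reflecting conditions on $\partial\Om$. The hat operation and this pair of inequalities were introduced by Conti, Terracini and Verzini \cite{CTV} for segregated states of reaction--diffusion systems. They used the hat to obtain a convexity property, and hence uniqueness, for a problem with a non-convex constraint. The same convexity is familiar for harmonic maps into trees \cite{GS}, and Wang and Zhang \cite{WZ} proved that, with Dirichlet data, the inequalities characterize the minimizer.

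Our first results are that $\cS$ is not empty, and that it has a single element $U$ unless some of the $a_i$ add up to exactly $1/2$. Thus uniqueness always holds for three colours, and for any odd number of colours with equal rates. We then prove that, on a lattice of mesh $1/n$, the stationary colouring approaches $\cS$ in all cases (Theorem \ref{general}). When $\cS=\{U\}$ much more is true. From any initial colouring, after $O(n^N)$ steps, all but a small fraction of the sites have the colour prescribed by $U$, except with probability $e^{-cn^N}$ (Theorem \ref{expo}). In equilibrium, with high probability, \emph{every} site of a given compact subset of $\omega_i$ has colour $i$ (Theorem \ref{nodust}).

As in \cite{GLPP,GP}, we use a Lyapunov function which is a sum of weights over the sites, and we estimate its drift through Dirichlet energies. The new point is the choice of the weights: there is one for each colour, namely a truncation of $u_i$. When colour $i$ captures a site $x$, the gain is then at least the truncation of $\wh u_i(x)$, whichever colour loses the site. The expected gain is a pairing between $U$ and the Green functions of the current territories, and the convexity behind \cite{CTV} shows that it has the right sign. No regularity of the territories is needed. The truncation is what allows us to treat point sources.

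The paper is organized as follows. Section \ref{ass} describes the model. Section \ref{extr} contains the convexity identity and the extremality conditions. In Sections \ref{class} and \ref{uniq} we construct the elements of $\cS$ and discuss their uniqueness. The drift is estimated in Section \ref{drift}, and the limit theorems are proved in Sections \ref{conv} and \ref{dust}. Section \ref{plane} is devoted to the planar case.

\section{Assumptions and notation}\label{ass}

Let $N\geq2$ and $k\geq3$. Let $\Om\subset\R^N$ be bounded, open and connected, with Lipschitz boundary. We assume the following throughout.
\begin{itemize}
\item[(A1)] The points $z_1,\dots,z_k\in\Om$ are distinct, $0<a_i<1/2$ and $\sum_ia_i=1$.
\item[(A2)] $(V_n,E_n)$ is a connected subgraph of the nearest neighbour graph on $n^{-1}\mathbb Z^N$, with $V_n\subset\overline\Om$. For each compact $K\subset\Om$ and $n$ large, it contains all lattice edges meeting $K$. The sites $z_i^n\in V_n$ converge to $z_i$.
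\end{itemize}
A \emph{colouring} is a map $\sigma:V_n\to\{1,\dots,k\}$. Competitive erosion is the Markov chain $(\sigma_t)$ on colourings with the following step. Choose a colour $i$ with probability $a_i$ and run a simple random walk $X$ on $(V_n,E_n)$ from $z_i^n$. The first site visited whose colour is not $i$, possibly $z_i^n$ itself, receives colour $i$. If there is no such site, nothing happens. We denote by $\pi_n$ any stationary law of this chain.

\begin{problem}
Describe the colouring under $\pi_n$ as $n\to\infty$, and the time needed to reach it.
\end{problem}

\begin{remark}
The bound on the rates cannot be relaxed beyond $1/2$. The number of sites not of colour $1$, when positive, decreases with probability $a_1$ and increases with probability at most $1-a_1$. If $a_1>1/2$ it therefore has geometric tails under $\pi_n$, and colour $1$ fills the domain. We do not treat the borderline case $a_1=1/2$.
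\end{remark}

\noindent{\bf Notation.}
For a $k$-tuple of functions or measures we write $\wh f_i=f_i-\sum_{j\neq i}f_j$. Note that $\sum_i\wh f_ig_i=\sum_if_i\wh g_i$. A $k$-tuple $V=(v_i)$ is \emph{segregated} if $v_i\geq0$ and $v_iv_j=0$ a.e.\ for $i\neq j$. We put
\[
|\nabla V|^2=\sum_i|\nabla v_i|^2,\qquad D(V,W)=\sum_i|v_i-w_i|.
\]
The inequality $-\Delta u\leq\mu$ includes the reflecting boundary condition. It means that
\[
\int_\Om\nabla u\cdot\nabla\phi\leq\langle\mu,\phi\rangle\qquad\text{for all }0\leq\phi\in C^\infty(\overline\Om),
\]
and similarly for $\geq$. If $u\in H^1(\Om)$ and $\mu$ acts continuously on $H^1(\Om)$, it extends by density to all nonnegative $\phi\in H^1(\Om)$. Finally, $\Gamma$ is the fundamental solution of $-\Delta$ in $\R^N$, and $c,C$ are positive constants independent of $n$.

\section{Convexity and extremality conditions}\label{extr}

\begin{lemma}\label{identity}
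If $V,W\in H^1(\Om)^k$ are segregated, then almost everywhere
\[
|\nabla D(V,W)|^2=|\nabla V|^2+|\nabla W|^2-2\sum_i\nabla v_i\cdot\nabla\wh w_i .
\]
\end{lemma}
\begin{proof}
Up to a null set, $\Om$ is covered by the sets on which all components other than $v_i$ and $w_j$ vanish. On such a set the gradients of the other components vanish a.e. Both sides equal $|\nabla(v_i-w_i)|^2$ if $i=j$, and $|\nabla(v_i+w_j)|^2$ if $i\neq j$.
\end{proof}

Let $\rho_1,\dots,\rho_k$ be nonnegative measures acting continuously on $H^1(\Om)$. For segregated $V\in H^1(\Om)^k$ we consider
\[
J_\rho(V)=\frac12\int_\Om|\nabla V|^2-\sum_i\langle\rho_i,\wh v_i\rangle=\frac12\int_\Om|\nabla V|^2-\sum_i\langle\wh\rho_i,v_i\rangle .
\]
The first part of the next statement adapts \cite[Theorem 5.1]{CTV}.

\begin{prop}\label{var}
\begin{itemize}
\item[(i)] Every minimizer $W$ of $J_\rho$ satisfies
\begin{equation}\label{ineq}
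-\Delta w_i\leq\rho_i,\qquad-\Delta\wh w_i\geq\wh\rho_i\qquad(i=1,\dots,k).
\end{equation}
\item[(ii)] Let $W\in H^1(\Om)^k$ be segregated, satisfy \eqref{ineq}, and have $\langle\rho_j,w_i\rangle=0$ for $i\neq j$. Then $\int_\Om|\nabla w_i|^2=\langle\rho_i,w_i\rangle$ for each $i$, and $W$ minimizes $J_\rho$.
\end{itemize}
\end{prop}
\begin{proof}
(i) Let $0\leq\phi\in C^\infty(\overline\Om)$ and $t>0$. First replace $w_i$ by $(w_i-t\phi)^+$. Then $\wh w_i$ decreases by at most $t\phi$, and no other $\wh w_j$ decreases. Minimality gives
\[
0\leq-t\int_\Om\nabla w_i\cdot\nabla\phi+t\langle\rho_i,\phi\rangle+O(t^2).
\]
Next let $v_i=(\wh w_i+t\phi)^+$ and $v_j=(w_j-t\phi)^+$ for $j\neq i$. Then $V$ is segregated, $\wh v_i=\wh w_i+t\phi$ and $D(V,W)=t\phi$, so that $\wh v_j\geq\wh w_j-t\phi$. Since $|\nabla V|=|\nabla\wh v_i|$ and $|\nabla W|=|\nabla\wh w_i|$, we obtain
\[
0\leq t\int_\Om\nabla\wh w_i\cdot\nabla\phi-t\langle\wh\rho_i,\phi\rangle+O(t^2).
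\]
Divide by $t$ and let $t\to0$ in both inequalities.

(ii) Testing both inequalities in \eqref{ineq} with $w_i$ gives the identity. Hence $J_\rho(W)=-\frac12\int|\nabla W|^2$. If $V$ is segregated, we test the second inequality with $v_i$ and use Lemma \ref{identity}:
\[
J_\rho(V)\geq\frac12\int_\Om|\nabla V|^2-\sum_i\int_\Om\nabla v_i\cdot\nabla\wh w_i=J_\rho(W)+\frac12\int_\Om|\nabla D(V,W)|^2 .\qedhere
\]
\end{proof}

\section{The class $\cS$: existence and first properties}\label{class}

\begin{defin}
A segregated $k$-tuple $U$ is \emph{admissible} if, for each $i$, the function $u_i-a_i\Gamma(\cdot-z_i)$ is harmonic near $z_i$ and $u_i\in H^1(\Om\setminus\overline{B_r(z_i)})$ for all small $r>0$. With $m_i=a_i\delta_{z_i}$, we set
\[
\cS=\{U\text{ admissible}:\ -\Delta u_i\leq m_i,\ \ -\Delta\wh u_i\geq\wh m_i\ \text{ for all }i\}.
\]
\end{defin}

\begin{teo}\label{exist}
The class $\cS$ is not empty.
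\end{teo}
\begin{proof}
For small $r$, let $\rho_i$ be the uniform measure of mass $a_i$ on $B_r(z_i)$. Denote by $\bar v_i$ the mean of $v_i$ over $\Om$. By the Poincar\'e inequality,
\[
J_\rho(V)\geq\tfrac12\|\nabla V\|_2^2-C_r\|\nabla V\|_2+\sum_i(1-2a_i)\bar v_i .
\]
So $J_\rho$ is coercive on segregated $k$-tuples, and has a minimizer $V=V^r$, which satisfies \eqref{ineq}. We claim that $V^r$ is bounded in $L^1(\Om)$ as $r\to0$.

Let $f$ be bounded with zero mean. The zero mean solution of the Neumann problem $-\Delta\psi=f$ satisfies the classical estimate $\|\psi\|_\infty\leq C\|f\|_\infty$. Testing $-\Delta v_i\leq\rho_i$ with $\psi+\|\psi\|_\infty$ gives $\int fv_i\leq C\|f\|_\infty$. Therefore
\begin{equation}\label{osc}
\|v_i-\bar v_i\|_{L^1(\Om)}\leq C,
\end{equation}
uniformly in $r$. Suppose that, say, $\bar v_1\to\infty$ along a sequence $r\to0$. By \eqref{osc}, $|\{v_1=0\}|\to0$. Hence for $j\neq1$ we have $|\{v_j>0\}|\to0$, and \eqref{osc} shows that $v_j$ is bounded in $L^1$. The subharmonic function $v_j-\Gamma*\rho_j$ is then bounded above on compact subsets of $\Om$. Since $\Gamma*\rho_j$ is uniformly integrable, $v_j\to0$ in $L^1_{\rm loc}(\Om)$.

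Choose $\phi_j\in C_c^\infty(\Om)$ with disjoint supports, with $0\leq\phi_j\leq1$ and $\phi_j=1$ near $z_j$. For $j\neq1$, testing $-\Delta\wh v_j\geq\wh\rho_j$ with $\phi_j$ yields
\[
-\int_\Om\nabla v_1\cdot\nabla\phi_j\geq a_j-o(1).
\]
Testing $-\Delta v_1\leq\rho_1$ with $1-\sum_{j\neq1}\phi_j$ shows that the sum of the left-hand sides is at most $a_1$. Thus $1-a_1\leq a_1$, contrary to (A1). The claim follows.

Fix a small ball $B$ centred at $z_i$, with Green operator $G_B$. For $j\neq i$ the functions $v_j$ are subharmonic near $\overline B$, so by the claim they are bounded on $\overline B$, uniformly in $r$. As $-\Delta\wh v_i\geq\rho_i$ in $B$, the maximum principle gives $\wh v_i\geq G_B\rho_i-C$ there. If $r$ is small, the right-hand side is positive on $B_{2r}(z_i)$. On this ball, then, $v_j=0$ for $j\neq i$, and \eqref{ineq} gives $-\Delta v_i=\rho_i$. The function $a_i\Gamma(\cdot-z_i)-\Gamma*\rho_i$ is nonnegative and vanishes outside $B_r(z_i)$. Adding it to $v_i$, for every $i$, produces an element of $\cS$.
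\end{proof}

Given $U\in\cS$ and a large number $M$, we shall write
\begin{equation}\label{trunc}
w_i=\min\{u_i,M\},\qquad g_i=(u_i-M)^+,\qquad A_i=\{u_i\geq M\},\qquad A=\bigcup_iA_i,
\end{equation}
with the convention $u_i(z_i)=+\infty$.

\begin{prop}\label{basic}
Let $U\in\cS$.
\begin{itemize}
\item[(a)] For $M$ large, $A_i$ is a compact, connected, smoothly bounded neighbourhood of $z_i$. It shrinks to $z_i$, and $M|A|\to0$, as $M\to\infty$. Moreover $-\Delta g_i=m_i-\rho_i$, where $\rho_i=|\nabla u_i|\,dS$ on $\partial A_i$ has mass $a_i$. The $k$-tuple $W$ satisfies \eqref{ineq}, minimizes $J_\rho$, and has $\int_\Om|\nabla W|^2=M$.
\item[(b)] $U$ is locally Lipschitz in $\Om\setminus\{z_1,\dots,z_k\}$. The sets $\omega_i=\{u_i>0\}$ are open and connected, and they cover $\Om$ up to a null set.
\end{itemize}
\end{prop}
\begin{proof}
(a) Let $r$ be small and $L=\max_{\partial B_r(z_i)}u_i$. Test $-\Delta u_i\leq m_i$ with the function equal to $(u_i-L)^+$ outside $B_r(z_i)$ and to $0$ inside. This shows that $u_i\leq L$ outside the ball. Near $z_i$, $u_i$ is $a_i\Gamma(\cdot-z_i)$ plus a harmonic function, so its radial derivative is negative. The assertions on $A_i$ and $g_i$ follow, and $M|A_i|\leq\int_{A_i}u_i\to0$. Subtracting the equations for the $g_i$ from the inequalities for $U$ gives \eqref{ineq}. Now apply Proposition \ref{var}(ii), noting that $\langle\rho_i,w_i\rangle=a_iM$.

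(b) By (a), away from the sources $U$ locally minimizes the Dirichlet integral among segregated $k$-tuples. Such minimizers are locally Lipschitz \cite[Theorem 8.1]{CTV}. If one of them is not identically zero on a connected open set, its zero set there has Hausdorff dimension at most $N-1$ (\cite{CL,GS}; see also \cite{OV}). Finally, suppose $\omega$ is a component of $\omega_i$ not containing $z_i$. Testing $-\Delta u_i\leq m_i$ with $u_i\chi_\omega$ gives $u_i\chi_\omega\equiv0$, which is absurd.
\end{proof}

\section{Uniqueness}\label{uniq}

The following comparison will give both the uniqueness theorem and the sign of the drift.

\begin{prop}\label{compare}
Let $U\in\cS$, and let $M$ be as in Proposition \ref{basic}(a). Let $P$ be admissible, with $-\Delta p_i\leq m_i$ for all $i$. Assume that in the interior of $A_i$ the function $p_i-a_i\Gamma(\cdot-z_i)$ is harmonic and $p_j=0$ for $j\neq i$. Then
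\[
\cB(P):=\sum_i\int_\Om\nabla p_i\cdot\nabla\wh w_i\leq M,
\]
with equality if and only if $P\in\cS$. In that case $D(P,U)$ is a constant $\kappa$, and there are signs $s_i=\pm1$ such that $p_i-u_i=s_i\kappa$ on $A_i$ and $\kappa\sum_is_ia_i=0$.
\end{prop}
\begin{proof}
Let $q_i=p_i-g_i\in H^1(\Om)$. It equals $p_i$ outside $A_i$. Inside $A_i$ it is harmonic with nonnegative trace, hence nonnegative. So $Q$ is segregated, $\langle\rho_j,q_i\rangle=0$ for $j\neq i$, and $-\Delta q_i\leq\rho_i$. Since $\nabla W=0$ on $A$, we may replace $p_i$ by $q_i$ in $\cB=\cB(P)$. Put
\[
E=\int_\Om|\nabla Q|^2,\qquad L=\sum_i\langle\rho_i,q_i\rangle=\sum_i\langle\wh\rho_i,q_i\rangle .
\]
Testing $-\Delta q_i\leq\rho_i$ and $-\Delta\wh w_i\geq\wh\rho_i$ with $q_i$, we find $E\leq L\leq\cB$. By Lemma \ref{identity},
\begin{equation}\label{key}
M-\cB=(\cB-E)+\int_\Om|\nabla D(Q,W)|^2\geq0 .
\end{equation}

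If $\cB=M$, then $E=L=M$ and $J_\rho(Q)=-M/2=J_\rho(W)$. So $Q$ is a minimizer, and Proposition \ref{var}(i) gives $-\Delta\wh q_i\geq\wh\rho_i$. Adding $-\Delta\wh g_i=\wh m_i-\wh\rho_i$, we obtain $P\in\cS$. Conversely, if $P\in\cS$, then $-\Delta\wh q_i\geq\wh\rho_i$, whence
\[
\cB=\sum_i\int_\Om\nabla\wh q_i\cdot\nabla w_i\geq\sum_i\langle\wh\rho_i,w_i\rangle=M .
\]

In the case of equality, \eqref{key} shows that $D(P,U)=D(Q,W)$ is a constant $\kappa$. On $A_i$ this reads $|q_i-M|=\kappa$, so $q_i=M+s_i\kappa$ for a sign $s_i$. The identity $L=M$ becomes $\kappa\sum_is_ia_i=0$.
\end{proof}

\begin{teo}\label{unique}
Suppose that $\cS$ has more than one element, and let $U\in\cS$. Then there are signs $s_i$ such that $\sum_is_ia_i=0$ and $h=\sum_is_iu_i$ is harmonic in $\Om\setminus\{z_1,\dots,z_k\}$. In particular, $\cS$ has exactly one element whenever
\begin{equation}\label{nonres}
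\sum_{i\in I}a_i\neq\tfrac12\qquad\text{for every }I\subset\{1,\dots,k\}.
\end{equation}
\end{teo}
\begin{proof}
Let $P\in\cS$, $P\neq U$. Proposition \ref{compare} applies for $M$ large and gives $D(P,U)\equiv\kappa>0$ and $\sum_is_ia_i=0$. On $\omega_i$ we have $D(P,U)=|\wh p_i-u_i|$. Since $\omega_i$ is connected, $\wh p_i-u_i=s_i\kappa$ there.

The function $h$ is harmonic in each $\omega_i\setminus\{z_i\}$, because there $\wh u_i=u_i$. Let now $U(x)=0$. Then $p_l(x)=\kappa$ for some $l$. Near $x$, the function $p_l$ is positive and harmonic, and $\kappa=D(P,U)=p_l-\wh u_l$. Comparing with the previous identity, we see that $s_l=1$ if $\omega_l$ meets this neighbourhood, and $s_j=-1$ for any other $\omega_j$ which meets it. Hence $h=\wh u_l=p_l-\kappa$ near $x$.
\end{proof}

\begin{remark}
By (A1), condition \eqref{nonres} is automatic for $k=3$. Some condition is needed in general. Let $\sum_is_ia_i=0$, and let $h$ solve the Neumann problem $-\Delta h=\sum_is_im_i$. If $\{h\neq t\}$ has $k$ components for all $t$ in an interval, then the restrictions of $|h-t|$ to these components form a one-parameter family in $\cS$. This happens for rates $\frac16,\frac13,\frac13,\frac16$, with alternating signs, at equally spaced sources along a thin rectangle.
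\end{remark}

\section{The drift estimate}\label{drift}

We measure the distance between a colouring and the partition $(\omega_i)$ of an element $U\in\cS$ by
\[
e_n(\sigma,U)=n^{-N}\,\#\{x\in V_n:\ x\notin\omega_{\sigma(x)}\}.
\]
By Proposition \ref{basic}(b), for every $\eta>0$ there is a compact subset of $\bigcup_i(\omega_i\setminus\{z_i\})$ which contains all but $\eta n^N$ sites of $V_n$, for $n$ large.

Fix $U\in\cS$ and $M$ large, with the notation \eqref{trunc}. Extend $W$ to a map in $H^1(\R^N)^k$ with values in the simplex $\{y_i\geq0,\ \sum_iy_i\leq M\}$, by composing any extension with the projection onto this simplex. For a function $f$ on $\R^N$, let $f^n(x)$ be its mean over the cube of side $1/n$ centred at the site $x$. Let $A_i^n$ be the set of sites whose cube lies in $A_i$. Then
\begin{equation}\label{extreme}
|\wh w_i^n|\leq M,\qquad\wh w_i^n=M\ \text{ on }A_i^n,\qquad\wh w_i^n=-M\ \text{ on }A_j^n\quad(j\neq i).
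\end{equation}
Our Lyapunov function and its expected decrease are
\[
Z_n(\sigma)=\sum_{x\in V_n}\ \sum_{j\neq\sigma(x)}w_j^n(x),\qquad
\Theta_n(\sigma)=\E\big[Z_n(\sigma_0)-Z_n(\sigma_1)\,\big|\,\sigma_0=\sigma\big].
\]
One step changes $Z_n$ by at most $M$.

\begin{prop}\label{driftprop}
Let $\sigma^n$ be any colourings of $V_n$, along any sequence $n\to\infty$. Then $\liminf\Theta_n(\sigma^n)\geq0$. If $\Theta_n(\sigma^n)\to0$, there is $P\in\cS$ such that, along a subsequence,
\[
\limsup e_n(\sigma^n,P)\leq|A| .
\]
\end{prop}
\begin{proof}
{\it Step 1: repainting near the sources.}
Let $\tilde\sigma^n$ be equal to $i$ on each $A_i^n$, and to $\sigma^n$ elsewhere. For a walk $X$ from $z_i^n$, let $\tau$ and $\tilde\tau$ be the first times at which it is on a site not of colour $i$, for $\sigma^n$ and $\tilde\sigma^n$ respectively. Note that $\tilde\tau<\infty$ almost surely. We claim that the step performed by $X$ on $\sigma^n$ decreases $Z_n$ by at least $\wh w_i^n(X_{\tilde\tau})$.

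Indeed, if $X_\tau$ has colour $j$, the decrease is $w_i^n(X_\tau)-w_j^n(X_\tau)\geq\wh w_i^n(X_\tau)$. This settles the case $\tau=\tilde\tau$. If $\tau<\tilde\tau$, then $X_\tau\in A_i^n$ and the decrease is $M$. If $\tilde\tau<\tau\leq\infty$, then $X_{\tilde\tau}\in A_j^n$ for some $j\neq i$, and $\wh w_i^n(X_{\tilde\tau})=-M$. In both cases the claim follows from \eqref{extreme}.

Introduce the Dirichlet form and the Green functions
\[
\cE_n(f,g)=n^{2-N}\sum_{\{x,y\}\in E_n}(f(x)-f(y))(g(x)-g(y)),\qquad
p_i^n(x)=\frac{a_in^{N-2}}{\deg x}\,\E_{z_i^n}\,\#\{t<\tilde\tau:X_t=x\}.
\]
The function $p_i^n$ vanishes outside $\{\tilde\sigma^n=i\}$, and is harmonic on this set except at $z_i^n$. Summation by parts gives, for every $f:V_n\to\R$,
\begin{equation}\label{green}
\cE_n(p_i^n,f)=a_i\big(f(z_i^n)-\E_{z_i^n}f(X_{\tilde\tau})\big).
\end{equation}
Since $\wh w_i^n(z_i^n)=M$ for $n$ large and $\sum_ia_i=1$, the claim yields
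\begin{equation}\label{lower}
\Theta_n(\sigma^n)\geq M-\sum_i\cE_n(p_i^n,\wh w_i^n).
\end{equation}

{\it Step 2: bounds.}
Write $p=p_i^n$. By \eqref{green}, for every $L>0$,
\begin{equation}\label{energy}
\cE_n(p\wedge L,p\wedge L)\leq\cE_n(p,p\wedge L)\leq a_iL .
\end{equation}
Fix $r$ such that $\overline{B_{2r}(z_i)}$ lies in the interior of $A_i$. Let $\lambda$ and $\Lambda$ be the minimum and the maximum of $p$ on the sites within distance $1/n$ of $\partial B_r(z_i)$. The discrete Harnack inequality \cite[Chapter 6]{LL} gives $\Lambda\leq C\lambda$. By the maximum principle, $p\geq\lambda$ in $B_r(z_i)$ and $p\leq\Lambda$ outside.

Take $j\neq i$ and a lattice path of length at most $Cn$ from $z_i^n$ to $z_j^n$, staying in a fixed compact subset of $\Om$. At least $cn^N$ translates of it join $B_r(z_i)$ to $A_j^n$ in the graph, and each edge lies on at most $Cn$ of them. Along each translate, $p\wedge\lambda$ drops from $\lambda$ to $0$. By the Cauchy--Schwarz inequality, $\cE_n(p\wedge\lambda,p\wedge\lambda)\geq c\lambda^2$. So \eqref{energy} gives $\lambda\leq C$. We conclude that, outside any ball centred at $z_i$, the functions $p_i^n$ and their energies are bounded independently of $n$.

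{\it Step 3: passage to the limit.}
Regard $p_i^n$ as a function which is constant on each lattice cube. By Step 2 and Rellich's theorem, along a subsequence, $p_i^n\to p_i$ in $L^2_{\rm loc}(\Om\setminus\{z_i\})$. The difference quotients of $p_i^n$ along the edges of $E_n$, extended by zero, converge to $\chi_\Om\nabla p_i$ weakly in $L^2$ outside any ball centred at $z_i$. Here we use (A2) and $|\partial\Om|=0$. Outside such a ball $p_i$ is bounded and belongs to $H^1$. The limit $P$ is segregated, and $p_j=0$ on $A_i$ for $j\neq i$.

If $f\in H^1(\R^N)$, the difference quotients of $f^n$ converge strongly in $L^2$ to $\nabla f$. Hence, if $f$ is also constant near $z_i$,
\begin{equation}\label{pairing}
\cE_n(p_i^n,f^n)\longrightarrow\int_\Om\nabla p_i\cdot\nabla f .
\end{equation}
By \eqref{green}, this limit is at most $a_if(z_i)$ when $f\geq0$. It equals $a_if(z_i)$ when $f$ has compact support in the interior of $A_i$. Thus $p_i$ is nonnegative and harmonic in that interior, away from $z_i$. By B\^ocher's theorem it is a multiple of $\Gamma(\cdot-z_i)$ plus a harmonic function, and the last identity shows that the multiple is $a_i$. Splitting a test function into a part supported near $z_i$ and a part vanishing near $z_i$, we obtain $-\Delta p_i\leq m_i$.

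{\it Step 4: conclusion.}
Proposition \ref{compare} applies to $P$. By \eqref{lower} and \eqref{pairing}, along our subsequence,
\[
\liminf\Theta_n(\sigma^n)\geq M-\cB(P)\geq0 .
\]
As every subsequence has a further subsequence with this property, the first assertion follows. If $\Theta_n(\sigma^n)\to0$, then $\cB(P)=M$, so $P\in\cS$. On a compact subset of $\{p_i>0\}\setminus\{z_i\}$, the functions $p_i^n$ converge in measure to a function bounded away from zero. Hence all but $o(n^N)$ of its sites have $\tilde\sigma^n=i$. This proves that $e_n(\tilde\sigma^n,P)\to0$. Finally, $\sigma^n$ and $\tilde\sigma^n$ differ at no more than $|A|n^N$ sites.
\end{proof}

\section{Convergence of the territories}\label{conv}

Our first limit theorem does not require uniqueness.

\begin{teo}\label{general}
Under (A1) and (A2), for every $\eta>0$,
\[
\lim_{n\to\infty}\pi_n\Big(\inf_{U\in\cS}e_n(\sigma,U)>\eta\Big)=0 .
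\]
\end{teo}
\begin{proof}
Fix an element of $\cS$ and choose $M$ with $|A|<\eta$. Let $F_n$ be the event in the statement. Arguing by contradiction, we deduce from Proposition \ref{driftprop} that there are $\eps_n\to0$ and $\delta>0$ such that, for $n$ large, $\Theta_n\geq-\eps_n$ everywhere and $\Theta_n\geq\delta$ on $F_n$. By stationarity, $0=\E_{\pi_n}\Theta_n\geq\delta\pi_n(F_n)-\eps_n$.
\end{proof}

\begin{teo}\label{expo}
Assume that $\cS=\{U\}$, as is the case under \eqref{nonres}. For every $\eta>0$ there are $c,T>0$ such that, for $n$ large, every initial colouring and every $t\geq Tn^N$,
\[
\mathbb P\big(e_n(\sigma_t,U)>\eta\big)\leq e^{-cn^N}.
\]
In particular $\pi_n(e_n(\sigma,U)>\eta)\leq e^{-cn^N}$.
\end{teo}
\begin{proof}
Choose compact sets $K_i\subset\omega_i\setminus\{z_i\}$ which together contain all but $\eta n^N/2$ sites. Choose $\kappa>0$ with $u_i\geq2\kappa$ on $K_i$ for all $i$. Put $\eps=\kappa\eta/4$, and fix $M\geq2\kappa$ so large that $M|A|<\eps$.

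For $n$ large, a site of $K_i$ whose colour is not $i$ contributes at least $\kappa$ to $Z_n$. Hence
\begin{equation}\label{imply}
e_n(\sigma,U)>\eta\quad\Longrightarrow\quad Z_n(\sigma)>2\eps n^N .
\end{equation}
On the other hand, every site contributes at most $M$. Sites of colour $i$ in a fixed compact subset of $\omega_i$ contribute nothing when $n$ is large. Therefore $n^{-N}Z_n(\sigma)\leq Me_n(\sigma,U)+o(1)$, uniformly in $\sigma$. Since $M|A|<\eps$, Proposition \ref{driftprop} provides $\delta\in(0,M)$ such that $\Theta_n\geq\delta$ on $\{Z_n\geq\eps n^N\}$, for $n$ large.

We finish with the usual exponential drift argument \cite{H}. Let $\theta=\delta/(2M^2)$ and $\Phi_t=\E\exp(\theta Z_n(\sigma_t))$. Using $e^y\leq1+y+y^2$ for $|y|\leq1$, we get
\[
\Phi_{t+1}\leq(1-\theta\delta/2)\,\Phi_t+e^{\theta(\eps n^N+M)} .
\]
As $\Phi_0\leq e^{Cn^N}$, it follows that $\Phi_t\leq Ce^{\theta\eps n^N}$ for $t\geq Tn^N$, with $T$ large. Markov's inequality and \eqref{imply} complete the proof.
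\end{proof}

\begin{remark}
Both occurrences of $n^N$ in Theorem \ref{expo} are of optimal order. Each step changes at most one site. Moreover, with probability $a_1^{|V_n|}$ colour $1$ is chosen $|V_n|$ times in a row, and then it occupies the whole graph.
\end{remark}

\begin{remark}
In Proposition \ref{driftprop}, the $k$ walkers need to see the same colouring only to ensure that $P$ is segregated. This is still true if they see colourings which differ at $k$ sites or fewer. Hence, when $a_i=1/k$, the proofs of Theorems \ref{general} and \ref{expo} also apply if the colours move in cyclic order and a step means a full round.
\end{remark}

\section{Absence of foreign sites}\label{dust}

Theorem \ref{expo} still allows a small density of foreign sites inside a territory. We now exclude them.

\begin{teo}\label{nodust}
Assume that $\cS=\{U\}$, and let $K\subset\omega_i$ be compact. Then, for $n$ large,
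\[
\pi_n\big(\sigma(x)=i\text{ for all }x\in K\cap V_n\big)\geq1-\exp\big(-c\,n^{1/(4N)}\big).
\]
\end{teo}

Since $\omega_i$ is connected, there is a smooth connected open set $O$ with $K\cup\{z_i\}\subset O\subset\subset\omega_i$. Let $O_r=\{x\in O:{\rm dist}(x,\partial O)>r\}$. Fix $r_0>0$ so small that, for $r\leq5r_0$, the sets $O_r$ are smooth and connected and contain $K\cup\{z_i\}$.

Call a site \emph{foreign} if its colour is not $i$, and let $Y_r(\sigma)$ be the number of foreign sites in $O_r$. One step changes $Y_r$ by at most one. Let $b_r^+(\sigma)$ and $b_r^-(\sigma)$ be the probabilities that it increases and that it decreases. We need two estimates. The first is of the ``thin tentacle'' type known in internal DLA \cite{JLS}. The basic random walk bounds used below can be found in \cite{LL}.

\begin{lemma}\label{rates}
There is $\beta>0$ such that, for $n$ large, $0\leq r\leq2r_0$ and $0<s\leq r_0$:
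\begin{itemize}
\item[(a)] $b_{r+s}^+\leq C\exp\big(-c\,sn\,(1+Y_r)^{-1/N}\big)$;
\item[(b)] if $s\geq n^{-2/3}$, then $b_r^-\geq c\,s^\beta\,n^{-N}Y_{r+s}$;
\item[(c)] if $Y_r\geq\frac12n^{N-1/2}$, then $b_r^-\geq c\,(n^{-N}Y_r)^{\beta+1}$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) For $Y_{r+s}$ to increase, a walker of another colour must reach $O_{r+s}$ through foreign sites. It starts outside $O$. Consider the ball of radius $R=s n/2-2$, in lattice units, centred at its first position in $O_{r+s/2}$. This ball lies in $O_r\setminus O_{r+s}$, and the walker must leave it after visiting only foreign sites in it.

On $\mathbb Z^N$ one has $\sup_y\mathbb P(X_\ell=y)\leq C\ell^{-N/2}$. So there is an integer $1\leq\ell\leq C(1+Y_r)^{2/N}$ such that, from any starting point, the walk is on a foreign site of $O_r$ at time $\ell$ with probability at most $1/2$. It stays on such sites for $L\ell$ steps with probability at most $2^{-L}$. By Azuma's inequality, it leaves the ball within $L\ell$ steps with probability at most $2N\exp(-R^2/(2NL\ell))$. If $R\geq\sqrt\ell$, take $L=\lceil R/\sqrt\ell\,\rceil$. Otherwise (a) is trivial, for $C$ large.

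(b) Let $G(x)$ be the expected number of visits to $x$ by a walk from $z_i^n$ before it leaves $O_r$. On a fixed small ball around $z_i$ we have $G\geq cn^{2-N}$. A point of $O_{r+s}$ is joined to that ball by a Harnack chain of at most $C(1+|\log s|)$ balls in $O_r$: first follow the inner normal with geometrically increasing radii, then use a bounded number of balls. Hence $G\geq cs^\beta n^{2-N}$ on $O_{r+s}$.

Let $F$ be the set of foreign sites in $O_{r+s}$, and let $q$ be the probability that the walk hits $F$ before leaving $O_r$. The expected exit time from $O_r$ is at most $Cn^2$, from any starting point. Thus
\[
cs^\beta n^{2-N}Y_{r+s}\leq\sum_{x\in F}G(x)\leq Cn^2q .
\]
If a walk of colour $i$ hits $F$ before leaving $O_r$, its first foreign site lies in $O_r$. So $b_r^-\geq a_iq$.

(c) The shell $O_r\setminus O_{r+s}$ contains at most $C(s+1/n)n^N$ sites. For $s=c_1n^{-N}Y_r$, with $c_1$ a small constant, it follows that $Y_{r+s}\geq Y_r/2$. Now apply (b).
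\end{proof}

\begin{proof}[Proof of Theorem \ref{nodust}]
For $l\geq0$ put
\[
\varrho_l=r_0(1-2^{-l}),\qquad\eta_l=\eta_0^{2^l},\qquad\eps_l=\pi_n\big(Y_{\varrho_l}>\eta_ln^N\big).
\]
With the constants of Lemma \ref{rates}, define
\[
\gamma_l=C\exp\big(-c\,2^{-l}\eta_l^{-1/N}\big),\qquad\delta_l=c\,(\eta_{l+1}/2)^{\beta+1}.
\]
If $\eta_0$ is small, then $2^l\leq\eta_l^{-1/(2N)}$ for all $l$. We can therefore fix $\eta_0$, independently of $n$, so that $\gamma_l\leq\delta_l/2$ for all $l$. By Theorem \ref{expo}, $\eps_0\leq e^{-cn^N}$.

Suppose that $\eta_{l+1}\geq n^{-1/2}$, and write $Y$ and $b^\pm$ for the quantities at $r=\varrho_{l+1}$. In equilibrium the transitions of $Y$ from $y$ to $y+1$ balance those from $y+1$ to $y$:
\[
\E_{\pi_n}[b^-;\,Y=y+1]=\E_{\pi_n}[b^+;\,Y=y].
\]
For $y\geq\eta_{l+1}n^N/2$, Lemma \ref{rates}(c) bounds the left-hand side below by $\delta_l\pi_n(Y=y+1)$. By Lemma \ref{rates}(a), the right-hand side is at most $\gamma_l\pi_n(Y=y)+\eps_l$. Thus
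\[
\pi_n(Y=y+1)\leq\tfrac12\,\pi_n(Y=y)+\eps_l/\delta_l .
\]
Iterating, and summing over the at most $Cn^N$ values $y>\eta_{l+1}n^N$, we obtain
\[
\eps_{l+1}\leq C\,2^{-n^{N-1/2}/2}+n^C\eps_l .
\]

Let $L$ be the last index with $\eta_L\geq n^{-1/2}$. Then $L=O(\log\log n)$ and $\eta_L<n^{-1/4}$. The recursion gives $\eps_L\leq e^{-n}$ for $n$ large. Since $Y_{r_0}\leq Y_{\varrho_L}$, we have shown that
\[
\pi_n\big(Y_{r_0}>n^{N-1/4}\big)\leq e^{-n}.
\]
Finally, we use Lemma \ref{rates}(b), then stationarity, then Lemma \ref{rates}(a):
\[
c\,n^{-N}\,\E_{\pi_n}Y_{3r_0}\leq\E_{\pi_n}b_{2r_0}^-=\E_{\pi_n}b_{2r_0}^+\leq e^{-n}+C\exp\big(-c\,n^{1/(4N)}\big).
\]
As $K\subset O_{3r_0}$, the theorem follows from Markov's inequality.
\end{proof}

\section{Further properties in dimension $N=2$}\label{plane}

In the plane, the limit shape has the invariance which Propp predicted for two colours. It is also described by a quadratic differential, like the stationary droplets of \cite{VW}.

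\begin{prop}
Let $N=2$.
\begin{itemize}
\item[(a)] Let $f:\Om\to\Om'$ be a conformal map between bounded Lipschitz domains, and let $\cS'$ be the class defined in $\Om'$ by the sources $f(z_i)$ and the same rates. Then $U'\mapsto U'\circ f$ is a bijection from $\cS'$ to $\cS$.
\item[(b)] If $U\in\cS$, the function $\Psi=4\sum_i(\partial_zu_i)^2$ is holomorphic away from the sources, and
\[
\Psi(z)=\frac{a_i^2}{4\pi^2(z-z_i)^2}+O\big(|z-z_i|^{-1}\big)\qquad\text{as }z\to z_i .
\]
Along every regular arc separating two territories, $\Psi\,dz^2\leq0$.
\end{itemize}
\end{prop}
\begin{proof}
(a) Away from its source, $u'_i$ is bounded and has finite Dirichlet integral, and these properties pass to $u_i'\circ f$. The function $\Gamma(f(z)-f(z_i))-\Gamma(z-z_i)$ is harmonic near $z_i$. So admissibility is preserved. By density, the inequalities defining the class hold for all bounded nonnegative test functions with finite Dirichlet integral which are smooth near the sources. This family of test functions and the pairing $\int\nabla u\cdot\nabla\phi$ are conformally invariant.

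(b) Away from the sources, $U$ locally minimizes the Dirichlet integral. Inner variations give $\partial_{\bar z}\Psi=0$ in the sense of distributions. The expansion follows from the form of $u_i$ near $z_i$. Near a regular arc between $\omega_i$ and $\omega_j$, the function $h=u_i-u_j$ is harmonic and $\Psi=(2\partial_zh)^2$. Along the arc, $dh={\rm Re}\,(2\partial_zh\,dz)=0$.
\end{proof}

\begin{remark}
Let $\Om$ be a disc, with three sources of equal rates at the vertices of a concentric equilateral triangle. Divide the disc into the three equal sectors symmetric about the sources. Let $u_i$ be one third of the Green function of the $i$th sector with pole $z_i$, with Dirichlet conditions on the radii and Neumann conditions on the arc. By symmetry, the normal derivatives match across each radius, so $U\in\cS$. By Theorems \ref{unique} and \ref{nodust}, the three colours divide the disc into sectors of angle $2\pi/3$.
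\end{remark}

\begin{thebibliography}{99}
\bibitem{CL} L.~A. Caffarelli, F.-H. Lin, Singularly perturbed elliptic systems and multi-valued harmonic functions with free boundaries, \emph{J. Amer. Math. Soc.} 21 (2008), 847--862.
\bibitem{CTV} M. Conti, S. Terracini, G. Verzini, A variational problem for the spatial segregation of reaction--diffusion systems, \emph{Indiana Univ. Math. J.} 54 (2005), 779--815. Theorem numbers refer to the 2003 arXiv version.
\bibitem{GLPP} S. Ganguly, L. Levine, Y. Peres, J. Propp, Formation of an interface by competitive erosion, \emph{Probab. Theory Related Fields} 168 (2017).
\bibitem{GP} S. Ganguly, Y. Peres, Competitive erosion is conformally invariant, \emph{Comm. Math. Phys.} 362 (2018).
\bibitem{GS} M. Gromov, R. Schoen, Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one, \emph{Publ. Math. IH\'ES} 76 (1992), 165--246.
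\bibitem{H} B. Hajek, Hitting-time and occupation-time bounds implied by drift analysis with applications, \emph{Adv. in Appl. Probab.} 14 (1982), 502--525.
\bibitem{JLS} D. Jerison, L. Levine, S. Sheffield, Logarithmic fluctuations for internal DLA, \emph{J. Amer. Math. Soc.} 25 (2012), 271--301.
\bibitem{LBG} G.~F. Lawler, M. Bramson, D. Griffeath, Internal diffusion limited aggregation, \emph{Ann. Probab.} 20 (1992), 2117--2140.
\bibitem{LL} G.~F. Lawler, V. Limic, \emph{Random Walk: A Modern Introduction}, Cambridge University Press, 2010.
\bibitem{OV} R. Ognibene, B. Velichkov, A survey on the optimal partition problem, arXiv:2510.08241.
\bibitem{VW} F. Viklund, D. Witt Nystr\"om, Competitive Hele-Shaw flow and quadratic differentials, preprint, 2024.
\bibitem{WZ} K. Wang, Z. Zhang, Some new results in competing systems with many species, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 27 (2010), 739--761.
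\end{thebibliography}

\end{document}
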